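\documentclass[12pt]{article}

\usepackage{latexsym,amsfonts,amsmath,amssymb}
\newtheorem{theorem}{\textsf{Theorem}}[section]
\newtheorem{lemma}{\textsf{Lemma}}[section]
\newtheorem{rem}{\textsf{Remark}}
\newtheorem{defin}{\textsf{Definition}}

\title{A symmetry theorem for solitary water waves with stagnation points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A steady two-dimensional water wave which tends to a laminar flow at one infinity and lies on one side of this flow is shown to be either a symmetric solitary wave or a monotone bore. The speed is arbitrary, the fluid may be rotational and stratified, and stagnation points, critical layers, overhanging and singular free surfaces are allowed. Instead of moving planes we use the flow force of a monotone envelope of the stream function. The same argument gives uniqueness of monotone bores. For two classical models we show that the one-sidedness holds automatically at critical and supercritical speeds.
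\end{abstract}

\section{Introduction}

Let $\Pi=\mathbb R\times(0,H)$. A steady flow of a heavy ideal fluid in a domain $\Omega\subset\Pi$ is described by a (pseudo) stream function $\psi$ satisfying
\begin{equation}\label{eq}
\Delta\psi=G_t(y,\psi),\qquad G(y,t)=E(t)-g\rho(t)y,
\end{equation}
and the pressure is given by Bernoulli's law
\begin{equation}\label{pr}
p=G(y,\psi)-\tfrac12|\nabla\psi|^2 .
\end{equation}
Here $g>0$, $E$ is the Bernoulli function and $\rho>0$ is the density. Both functions are piecewise $C^{1,1}_{\rm loc}$ on $\mathbb R$, with a finite (possibly empty) set ${\cal T}$ of break points. We are interested in the question whether a solitary wave must be symmetric about a vertical line.

For supercritical irrotational waves this was proved by Craig and Sternberg \cite{CS}. Waves with vorticity were treated in \cite{Hur}, \cite{MM} and \cite{AW}, and it was shown in \cite{KLW} that unidirectional solitary waves in a homogeneous fluid are always supercritical. For a stratified fluid, Chen, Walsh and Wheeler \cite{CWW} established the symmetry of supercritical waves of elevation; see \cite{Sin} for two layers and \cite{Sur} for a survey. All these results concern flows without stagnation points, bounded by a regular graph. They rely on the method of moving planes, which can be started only if one has a maximum principle or precise asymptotics at infinity.

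On the other hand, there are solitary waves with a stagnation point at the crest \cite{AT}, with interior stagnation points \cite{KKL} and with overhanging profiles \cite{DDMW}; see also \cite{HW} and \cite{CWZ}. They are constructed in classes of even functions. Symmetry of certain periodic waves with stagnation points was obtained in \cite{LXZ}, but as far as we know the question has remained open for solitary waves. We answer it for waves of elevation and of depression, with no assumption on the speed, on the rate of decay or on the smoothness of the free surface. Let us first describe the class of solutions.

\begin{defin}\label{D1}
A flow is a Lipschitz function $\psi$ on $\overline\Pi$ together with a connected open set $\Omega\subset\Pi$ such that the following holds.

{\rm (a)} Either $\Omega=\Pi$ (rigid lid; then we put $y_1=H$), or (free surface) $0\notin{\cal T}$ and for some $0<y_1<y_2<H$
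$$
\{0<y\le y_1\}\subset\Omega\subset\{y<y_2\},\qquad \Pi\setminus\Omega=\{\psi=0\}\cap\{y_1\le y<H\}.
$$
The free surface $\Gamma=\partial\Omega\cap\Pi$ has zero area.

{\rm (b)} The set of interfaces $I=\{X\in\Omega:\psi(X)\in{\cal T}\}$ is a one-dimensional $C^1$ submanifold. Near each $X\in I$ the function $\psi$ is $C^1$ up to $I$ from both sides, and $\psi-\psi(X)$ has opposite signs on these sides.

{\rm (c)} $\psi\in C^2(\Omega\setminus I)$ solves (\ref{eq}), and the pressure (\ref{pr}) extends to a continuous function on $\Pi$ vanishing outside $\Omega$.

{\rm (d)} $\psi$ is constant on each of the lines $y=0$, $y=H$ and is $C^1$ near them.
\end{defin}

The data $E$, $\rho$, $H$ and $y_1$ are the same for all flows under consideration. Horizontal translates and reflections of flows are flows.

\begin{rem}
Condition (a) requires that above the level $y_1$ the surface value of $\psi$ is not taken inside the fluid. It puts no restriction on the critical points of $\psi$. The surface may overhang, have corners or be disconnected.
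\end{rem}

\begin{defin}
A flow $\Psi$ is laminar if it depends only on $y$; it occupies a strip $0<y<d$. A flow $\psi$ tends to $\Psi$ at $+\infty$ if $\psi(x,y)\to\Psi(y)$ as $x\to+\infty$ for every $y$, and $x$ is bounded above on $\Omega\cap\{y>d+\delta\}$ for every $\delta>0$. The definition at $-\infty$ is similar. A non-laminar flow having laminar limits at both infinities is a solitary wave if these limits coincide, and a bore otherwise.
\end{defin}

Our principal result reads as follows.

\begin{theorem}\label{T1}
Let a flow $\psi$ tend to a laminar flow $\Psi$ at $+\infty$, and let $\psi\ge\Psi$ in $\Pi$, $\psi\not\equiv\Psi$. Then one of the following holds:

{\rm (i)} there is $\lambda\in\mathbb R$ such that $\Omega$ and $\psi$ are symmetric about the line $x=\lambda$, and $\psi_x<0$ in $(\Omega\setminus I)\cap\{x>\lambda\}$;

{\rm (ii)} $\psi_x<0$ in the whole of $\Omega\setminus I$.

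In particular, (i) holds if $\psi$ is a solitary wave.
\end{theorem}

The case $\psi\le\Psi$ reduces to this one if we replace $\psi$, $E(t)$, $\rho(t)$ by $-\psi$, $E(-t)$, $\rho(-t)$. In the absence of stagnation, the two inequalities say that every streamline lies above, or every streamline lies below, its limiting height. Thus they extend the usual notions of a wave of elevation and of depression. Note that nothing is assumed at $-\infty$.

\begin{theorem}\label{T2}
Two bores which are non-increasing in $x$ and have the same limits at $-\infty$ and at $+\infty$ coincide up to a horizontal translation.
\end{theorem}

In Sections \ref{SV} and \ref{SL} we derive the sign condition of Theorem \ref{T1} from the properties of $\Psi$ alone, for homogeneous water with arbitrary vorticity and for two layers in a channel.

The proofs are based on the envelope
\begin{equation}\label{env}
w_\lambda(x,y)=\min_{|s|\le x}\psi(\lambda+s,y),\qquad x>0.
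\end{equation}
It is a supersolution, monotone in $x$, and therefore its flow force does not increase. But the flow force of $w_\lambda$ starts from that of $\psi$ and ends no lower than that of $\Psi$, and these two numbers are equal. Hence $\psi$ and its reflection cannot cross transversally on the envelope. This forces the midpoints of horizontal chords of the level sets to lie on one vertical line.

The closest relative of this argument is Brock's continuous Steiner symmetrization \cite{Br}, which also yields a local symmetry from the absence of an energy loss. Midpoints of chords appear in the Alexandrov function of \cite{KKS}, and the variational role of the flow force goes back to Benjamin \cite{Ben}.

We use the following notation. A pair $(y,t)$ is called {\it regular} unless $t\in{\cal T}$, or $t=0$ and $y\ge y_1$. So $(x,y)\in\Omega\setminus I$ if and only if $(y,\psi(x,y))$ is regular. We put $\widehat G(y,0)=0$ for $y\ge y_1$ and $\widehat G=G$ otherwise; the values for $t\in{\cal T}$ play no role. For Lipschitz functions $v(x,y)$ and $\phi(y)$ we set
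$$
J[v]=v_x\nabla v-\Big(\tfrac12|\nabla v|^2+\widehat G(y,v)\Big)e_1,\qquad
\sigma[v]=-J[v]\cdot e_1=\tfrac12(v_y^2-v_x^2)+\widehat G(y,v),
$$
$$
S[v](x)=\int\limits_0^H\sigma[v](x,y)\,dy,\qquad
{\cal A}(\phi)=\int\limits_0^H\Big(\tfrac12\phi'^2+\widehat G(y,\phi)\Big)dy .
$$
The quantity $S$ is the flow force. With $p[v]=\widehat G(y,v)-\frac12|\nabla v|^2$ we have
\begin{equation}\label{Jv}
J[v]\cdot\nabla v=-p[v]\,v_x .
\end{equation}
Finally, $\chi_\varepsilon(t)=\min\{1,(|t|/\varepsilon-1)_+\}$. This function vanishes for $|t|\le\varepsilon$ and equals $1$ for $|t|\ge2\varepsilon$.

\section{Flow force of monotone envelopes}

\subsection{Conservation of the flow force}

The next lemma is well known for smooth surfaces. We check it in our class.

\begin{lemma}\label{L1}
For every flow the function $S[\psi]$ is a.e.\ constant. If $\psi$ tends to $\Psi$ at one of the infinities, this constant equals ${\cal A}(\Psi)$.
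\end{lemma}

{\bf Proof.} We show that ${\rm div}\,J[\psi]=0$ in $\Pi$. In $\Omega\setminus I$ we have ${\rm div}\,J[\psi]=\psi_x(\Delta\psi-G_t)=0$, and $J[\psi]=0$ outside $\overline\Omega$. On $I$ the one-sided gradients are parallel to the normal $\nu$. Hence $J[\psi]\cdot\nu=-p\nu_1$ on both sides, and there is no jump.

In the case of a free surface, $\frac12|\nabla\psi|^2\to G(y,0)$ as we approach a point $(x,y)\in\Gamma$ from $\Omega$. Let $y_*$ be the zero of the decreasing function $G(\cdot,0)$. Then $\Gamma$, and hence $\Omega$, lies in $\{y\le y_*\}$.

Consider a small disc centered at a point of $\Gamma$ with $y<y_*$. It does not meet $I$, and $|\nabla\psi|\ge c>0$ in its intersection with $\Omega$. Let $\varphi\ge0$ be a test function in this disc. Testing (\ref{eq}) with $\varphi\chi_\varepsilon(\psi)\,{\rm sign}\,\psi$ we obtain
$$
\frac c\varepsilon\int\limits_{\{\varepsilon<|\psi|<2\varepsilon\}}\varphi|\nabla\psi|
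\le\frac1\varepsilon\int\limits_{\{\varepsilon<|\psi|<2\varepsilon\}}\varphi|\nabla\psi|^2\le C
$$
with $C$ independent of $\varepsilon$. Now we test ${\rm div}\,J[\psi]=0$ with $\varphi\chi_\varepsilon(\psi)$ and use (\ref{Jv}):
$$
\Big|\int\chi_\varepsilon(\psi)J[\psi]\cdot\nabla\varphi\Big|\le\frac Cc\,\sup\{|p(X)|:X\in{\rm supp}\,\varphi,\ |\psi(X)|\le2\varepsilon\}.
$$
The right-hand side tends to zero by (c). Thus ${\rm div}\,J[\psi]=0$ off the line $y=y_*$. This line is removable, since $J[\psi]\to0$ locally uniformly in $x$ as $y\to y_*$.

By (d), the component $\psi_x\psi_y$ of $J[\psi]$ vanishes on $\partial\Pi$, and the first assertion follows.

Let $\psi$ tend to $\Psi$. The convergence is uniform in $y$ because $\psi$ is Lipschitz. For a.e.\ $y<d$ the pair $(y,\Psi(y))$ is regular, and interior estimates for (\ref{eq}) give $\nabla\psi(x,y)\to(0,\Psi'(y))$. For $y>d$ we eventually have $\sigma[\psi](x,y)=0$. Therefore
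\begin{equation}\label{lim}
\sigma[\psi](x,y)\to\sigma[\Psi](y)\qquad\mbox{for a.e. }y,
\end{equation}
and dominated convergence completes the proof.\hfill$\square$

\subsection{Unique continuation}

We use Carleman's theorem \cite{Car} in the following standard form: if $v\in W^{2,2}_{\rm loc}$ satisfies $|\Delta v|\le C|v|$ in a disc and vanishes on a non-empty open subset, then $v\equiv0$.

\begin{lemma}\label{L2}
If two flows $\psi_1$, $\psi_2$ coincide on a non-empty open subset of $\Omega_1$, then $\Omega_1=\Omega_2$ and $\psi_1\equiv\psi_2$.
\end{lemma}

{\bf Proof.} Let $U$ be the interior of $\{\psi_1=\psi_2\}\cap\Omega_1$, and let $X\in\overline U\cap\Omega_1$. Then $\psi_1(X)=\psi_2(X)=:t$, and $X\in\Omega_2$ by (a). If $t\notin{\cal T}$, Carleman's theorem applied to $v=\psi_1-\psi_2$ gives $X\in U$.

Let $t\in{\cal T}$. The curve $I_1$ divides a small neighbourhood of $X$ into two connected parts. One of them meets $U$ and, by the previous case, is contained in $U$. Hence $I_1\subset I_2$ near $X$, so these two curves coincide there. On the other side, the boundary values of $\nabla\psi_1$ and $\nabla\psi_2$ are normal to the curve. They have the same direction by (b) and the same length by the continuity of the pressure. Thus $v$ is $C^1$ near $X$ and satisfies $|\Delta v|\le C|v|$ off a $C^1$ curve. Therefore it belongs to $W^{2,2}_{\rm loc}$, and again $X\in U$.

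Since $\Omega_1$ is connected, $U=\Omega_1\subset\Omega_2$. It remains to interchange the two flows.\hfill$\square$

\subsection{Monotone supersolutions}

\begin{defin}
Let $u_1$, $u_2$ be flows and let $-\infty\le x_0<\infty$. A Lipschitz function $w$ on $(x_0,\infty)\times[0,H]$ is called admissible if it is non-increasing in $x$, is constant on each of the lines $y=0$, $y=H$, and has the following properties.

{\rm (A1)} For every interior point $X$ there is a flow $u$ such that $u\ge w$ near $X$ and $u(X)=w(X)$.

{\rm (A2)} $w\le\min\{u_1,u_2\}$, and $w_x=0$ wherever this inequality is strict.

{\rm (A3)} For a.e.\ $y$ the function $w(\cdot,y)$ takes each value from ${\cal T}$ at no more than one point, and $u_1\ne u_2$ at such a point.
\end{defin}

\begin{lemma}\label{L3}
If $w$ is admissible, then $\mu={\rm div}\,J[w]$ is a non-negative measure, and
\begin{equation}\label{bal}
\int\varphi(x)\,d\mu=\int S[w](x)\,\varphi'(x)\,dx\qquad\mbox{for all}\quad\varphi\in C_0^\infty(x_0,\infty).
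\end{equation}
\end{lemma}

{\bf Proof.} First we work in a small disc where $(y,w)$ is regular. The function $f=G_t(y,w)$ is Lipschitz there, so $f=\Delta h$ with $h\in C^2$. By (A1), at every point $w-h$ is touched from above by a $C^2$ function whose Laplacian vanishes at this point. Hence $w-h-k-\delta|X|^2$ has no local minimum for any harmonic $k$ and $\delta>0$. So $w-h$ is superharmonic, that is, $\Delta w\le f$ in the sense of distributions. The mollifications satisfy $\Delta w^\delta\le f^\delta$ and $w^\delta_x\le0$, whence
$$
{\rm div}\Big(w^\delta_x\nabla w^\delta-\tfrac12|\nabla w^\delta|^2e_1\Big)=w^\delta_x\Delta w^\delta\ge w^\delta_xf^\delta .
$$
Since $\nabla w^\delta\to\nabla w$ in $L^2_{\rm loc}$ and $w_xf=\partial_xG(y,w)$, we get $\mu\ge0$ on the open set where $(y,w)$ is regular.

Next, take a point where $(y,w)$ is not regular, and let $t$ be the value of $w$ there. Let $\varphi\ge0$ be a test function supported in a small neighbourhood of this point. The support of $\varphi\chi_\varepsilon(w-t)$ lies in the regular set, so (\ref{Jv}) gives
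\begin{equation}\label{cut}
0\le-\int\chi_\varepsilon(w-t)\,J[w]\cdot\nabla\varphi+\int\varphi\,p[w]\,\partial_x\chi_\varepsilon(w-t).
\end{equation}
By monotonicity, $\int|\partial_x\chi_\varepsilon(w-t)|\,dx\le2$ for every $y$. By (A2), at almost every point where the last integrand is non-zero we have $w=u_j$ and $\nabla w=\nabla u_j$ for some $j\in\{1,2\}$. At such points $p[w]$ equals the pressure $p_j$ of the flow $u_j$. There are two cases.

Let $t=0$ and $y\ge y_1$. Then $y>y_1$ by (A1) and (a). The functions $p_j$ are continuous and vanish on $\{u_j=0\}\cap{\rm supp}\,\varphi$. So the last term in (\ref{cut}) tends to zero. Moreover, $J[w]=0$ a.e.\ on $\{w=0\}\cap{\rm supp}\,\varphi$.

Let $t\in{\cal T}$. By (A3) the set $\{w=t\}$ has zero area. Fix $y$ as in (A3). If $w(\cdot,y)$ omits the value $t$, the integral in $x$ vanishes for small $\varepsilon$. Otherwise $w(x^*,y)=t$ at exactly one point, and near $x^*$ only one of the functions $u_j$ can coincide with $w$. For small $\varepsilon$ the measure $\partial_x\chi_\varepsilon(w-t)\,dx$ has zero total mass, and its support shrinks to $x^*$. Since $\varphi p_j$ is continuous, the integral in $x$ tends to zero. By dominated convergence, so does the last term in (\ref{cut}).

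In both cases we arrive at $-\int J[w]\cdot\nabla\varphi\ge0$. Thus $\mu\ge0$ everywhere.

To prove (\ref{bal}), we apply $\mu$ to $\varphi(x)\chi_\varepsilon(r(y))$, where $r(y)=\min\{y,H-y\}$. Since $w$ is Lipschitz, monotone in $x$ and constant on the walls, $\int|w_x(x,y)|\,dx\le Cr(y)$. Therefore the term containing $w_xw_y$ is $O(\varepsilon)$, and (\ref{bal}) follows as $\varepsilon\to0$.\hfill$\square$\medskip

By (\ref{bal}), $S[w]$ coincides a.e.\ with a non-increasing function, and the total mass of $\mu$ is $S[w](x_0+)-S[w](+\infty)$.

\begin{lemma}\label{L4}
Let $w$ be admissible and let $\mu=0$. Suppose that $w=\min\{u_1,u_2\}$ near a point $X$ where $(y,w)$ is regular, $u_1=u_2$, $\partial_xu_1<0$ and $\partial_xu_2<0$. Then $\nabla u_1(X)=\nabla u_2(X)$.
\end{lemma}

{\bf Proof.} Otherwise $\{u_1=u_2\}$ is a $C^1$ curve near $X$. On it $\nabla u_1-\nabla u_2=\alpha\nu$, where $\nu$ is the unit normal and $\alpha\ne0$. Put $\bar u=(u_1+u_2)/2$. The jump of the normal component of $J[w]$ across the curve is
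$$
(J[u_1]-J[u_2])\cdot\nu=(\alpha\bar u_x+\alpha\nu_1\bar u_\nu)-\alpha\bar u_\nu\nu_1=\alpha\bar u_x\ne0,
$$
which contradicts $\mu=0$.\hfill$\square$

\subsection{The envelope of a wave}

\begin{lemma}\label{L5}
Let $\psi$ tend to $\Psi$ at $+\infty$. Suppose that either $\psi\ge\Psi$ or $\psi$ tends to $\Psi$ also at $-\infty$. Put $\phi(y)=\inf_x\psi(x,y)$. Then for a.e.\ $\lambda$ the function (\ref{env}) is admissible, with
\begin{equation}\label{u12}
x_0=0,\qquad u_1(x,y)=\psi(\lambda+x,y),\qquad u_2(x,y)=\psi(\lambda-x,y),
\end{equation}
and the corresponding measure satisfies
\begin{equation}\label{main}
0\le\mu\big((0,\infty)\times(0,H)\big)\le{\cal A}(\Psi)-{\cal A}(\phi).
\end{equation}
\end{lemma}

{\bf Proof.} The function $w=w_\lambda$ is Lipschitz, non-increasing in $x$ and constant on the walls. Let the minimum defining $w(x',y')$ be attained at $s'$. If $s'\ge0$, then $|s'+x-x'|\le x$ for $x$ close to $x'$, and (A1) holds with $u=\psi(\lambda+s'+x-x',y)$. If $s'<0$, we take $u=\psi(\lambda+s'-x+x',y)$. If the minimum is not attained at $s=\pm x'$, then $w(\cdot,y')$ is constant near $x'$. This gives (A2).

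By Sard's theorem, almost every horizontal line is transversal to $I$. On such a line $\psi$ has no local minimum with a value in ${\cal T}$, so $w$ cannot be equal to this value on an interval. Moreover, the line meets $I$ in an at most countable set. Hence only countably many $\lambda$ are midpoints of pairs of its points, and (A3) holds for a.e.\ $\lambda$ by Fubini's theorem.

We may also assume that the line $x=\lambda$ meets $\Gamma\cup I$ in a null set and, by Lemma \ref{L1}, that $S[\psi](\lambda)={\cal A}(\Psi)$. Let $(\lambda,y)\notin\Gamma\cup I$, so that $\psi$ is $C^1$ and $\sigma[\psi]$ is continuous near this point. At nearby points of differentiability, $w$ has the same gradient as the function touching it from above. Hence $\sigma[w](x,y)=\sigma[\psi](\lambda+s,y)$ for some $|s|\le x$. Averaging over $0<x<\varepsilon$ and using dominated convergence we obtain
\begin{equation}\label{S0}
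S[w](0+)=S[\psi](\lambda)={\cal A}(\Psi).
\end{equation}

Now consider the functions $w(x+L,y)$ on $Q=(0,1)\times(0,H)$ as $L\to\infty$. They are uniformly Lipschitz and decrease to $\phi$, so they converge weakly in $W^{1,2}(Q)$. Their $x$-derivatives are bounded and have one sign, and therefore tend to zero in $L^2(Q)$.

We claim that $\widehat G(y,w(x+L,y))\to\widehat G(y,\phi(y))$ for a.e.\ $y$. This is evident if the infimum $\phi(y)$ is attained. If it is not, then $\phi(y)=\Psi(y)$ under either of our assumptions, and $y\le d$. For almost all such $y$ the pair $(y,\Psi(y))$ is regular, so $\widehat G(y,\cdot)$ is continuous at $\phi(y)$. This proves the claim.

By weak lower semicontinuity of the $L^2$ norm of $w_y$ we get $S[w](+\infty)\ge{\cal A}(\phi)$. Together with (\ref{S0}) this gives (\ref{main}).\hfill$\square$

\section{Symmetry of solitary waves and uniqueness of bores}

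\subsection{Proof of Theorem \protect\ref{T1}}

Under the assumptions of the theorem $\inf_x\psi=\Psi$. So (\ref{main}) shows that $\mu=0$ for a.e.\ $\lambda$.

We call a segment $[a,b]\times\{y\}$ a {\it chord} at the level $t$ if $(y,t)$ is regular and
$$
\psi(a,y)=\psi(b,y)=t,\qquad\psi(\cdot,y)>t\ \mbox{ on }(a,b),\qquad\psi_x(a,y)>0>\psi_x(b,y).
$$
By the implicit function theorem, every chord is included in a $C^1$ family of chords with endpoints $a(t,y)$, $b(t,y)$, where $(t,y)$ runs over a small disc. We claim that the midpoint $m=(a+b)/2$ is constant in this disc.

Suppose not. Then the values taken by $m$ on the set $\{\nabla m\ne0\}$ contain an interval. So we can find $(t,y)$ such that $\nabla m(t,y)\ne0$ and, for $\lambda=m(t,y)$, the envelope $w_\lambda$ is admissible with $\mu=0$. The function $\psi$ is strictly monotone in $x$ near the ends of the chord and exceeds $t$ between them. Hence near $X=((b-a)/2,y)$ the minimum in (\ref{env}) is attained at $s=\pm x$, that is, $w_\lambda=\min\{u_1,u_2\}$ with $u_j$ from (\ref{u12}). Lemma \ref{L4} gives $\nabla u_1(X)=\nabla u_2(X)$. But the equations $u_1(x,y)=t$ and $u_2(x,y)=t$ are solved by $x=b(t,y)-\lambda$ and $x=\lambda-a(t,y)$, respectively. Therefore $\nabla b=-\nabla a$ at our point, a contradiction.

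Thus $m$ equals a constant $\lambda$, and $u_1=u_2$ on an open subset of the fluid domain. By Lemma \ref{L2}, {\it the flow is symmetric about the vertical line through the midpoint of any chord}. Further, there is at most one axis of symmetry. Indeed, two axes make $\psi$ periodic in $x$, and then $\psi\equiv\Psi$.

Now let $\psi(x_1,y)<\psi(x_2,y)$ for some $x_1<x_2$. By Sard's theorem there is $t$ between these values such that $(y,t)$ is regular and $t$ is not a critical value of $\psi(\cdot,y)$. Since $t>\Psi(y)$, the component of $\{\psi(\cdot,y)>t\}$ containing $x_2$ is bounded. It gives a chord lying in $\{x>x_1\}$. Consequently, if there are no chords, then $\psi$ is non-increasing in $x$ in $\Pi$. If there is a chord, then $\psi$ is symmetric about a line $x=\lambda$, all chords are centered on this line, and $\psi$ is non-increasing for $x\ge\lambda$.

It remains to prove the strict inequalities. Locally in $\Omega\setminus I$ the right-hand side of (\ref{eq}) is Lipschitz. So $\psi_x\in W^{2,q}_{\rm loc}$ for all $q<\infty$ and $|\Delta\psi_x|\le C|\psi_x|$. If $\psi_x$ vanishes at a point of the region in question, then it vanishes near this point by the strong maximum principle. By Lemma \ref{L2}, all nearby vertical lines are then axes of symmetry, which is impossible.\hfill$\square$

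\subsection{Proof of Theorem \protect\ref{T2}}

Let $\psi_1$, $\psi_2$ be the bores and let $\Psi_\pm$ be their limits at $\pm\infty$. By Lemma \ref{L1}, ${\cal A}(\Psi_-)={\cal A}(\Psi_+)$. By Theorem \ref{T1}, $\partial_x\psi_j<0$ in $\Omega_j\setminus I_j$. Put
$$
x_0=-\infty,\qquad u_1(x,y)=\psi_1(x+\lambda,y),\qquad u_2=\psi_2,\qquad w=\min\{u_1,u_2\}.
$$
Conditions (A1) and (A2) are evident. On almost every horizontal line each $\psi_j$ takes a value from ${\cal T}$ at most once, so (A3) holds for a.e.\ $\lambda$ by Fubini's theorem. Almost everywhere $\sigma[w]$ equals $\sigma[u_1]$ or $\sigma[u_2]$. Hence (\ref{lim}) gives $S[w](\pm\infty)={\cal A}(\Psi_\pm)$, and $\mu=0$ for a.e.\ $\lambda$.

Choose a regular pair $(y,t)$ with $\Psi_+(y)<t<\Psi_-(y)$. Near it the equation $\psi_j(x,y)=t$ defines a $C^1$ function $x=b_j(t,y)$. If $b_1-b_2$ is not constant, there is a point where $\nabla b_1\ne\nabla b_2$ and $\lambda=b_1-b_2$ is one of the above values. This contradicts Lemma \ref{L4}. Thus $b_1-b_2$ is a constant $\lambda$, and $u_1\equiv u_2$ by Lemma \ref{L2}.\hfill$\square$

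\subsection{Application to waves with vorticity}\label{SV}

Consider a free surface flow with $\rho\equiv1$ and ${\cal T}=\emptyset$. In the next theorem only the limiting flow is required to be unidirectional. The wave itself may have eddies, overhangs and corners.

\begin{theorem}\label{T3}
Let $\psi$ be a solitary wave with $\psi>0$ in $\Omega$. Suppose that its limit satisfies $\Psi'<0$ on $[0,d]$ and is critical or supercritical:
\begin{equation}\label{Fr}
g\int\limits_0^d\frac{dy}{\Psi'(y)^2}\le1.
\end{equation}
Then $\psi\ge\Psi$, and assertion (i) of Theorem \ref{T1} holds.
\end{theorem}

{\bf Proof.} Put $M=\Psi(0)$ and define $q>0$ on $[0,M]$ by $\Psi'=-q(\Psi)$. By (\ref{eq}) and (\ref{pr}) the pressure in the laminar flow is $g(d-y)$. Hence
$$
G(y,t)=\tfrac12q(t)^2+g(d-y),\qquad0\le t\le M .
$$
The function $\phi=\inf_x\psi$ satisfies $0\le\phi\le\Psi$ and $\phi(0)=M$. Let $h\le d$ be its first zero and let $k=g(d-h)$. The integrand in ${\cal A}(\phi)$ is non-negative for $h<y<d$ and vanishes for $y>d$. On $(0,h)$ we use the inequality
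\begin{equation}\label{sq}
\tfrac12\phi'^2+\tfrac12q(\phi)^2\ge-\phi'\sqrt{q(\phi)^2+2k}-k
\end{equation}
and obtain
$$
{\cal A}(\phi)\ge\Lambda(k):=\int\limits_0^M\sqrt{q^2+2k}\,dt+\frac g2\Big(d-\frac kg\Big)^2 .
$$
We have $\Lambda(0)={\cal A}(\Psi)$ and $\Lambda'(0)=\int_0^Mq^{-1}dt-d=0$. For $k>0$, (\ref{Fr}) gives
$$
\Lambda''(k)=\frac1g-\int\limits_0^M(q^2+2k)^{-3/2}dt>0 .
$$
On the other hand, ${\cal A}(\phi)\le{\cal A}(\Psi)$ by (\ref{main}). Therefore $k=0$, and (\ref{sq}) is an equality a.e. This means that $\phi'=-q(\phi)$, so $\phi=\Psi$ and Theorem \ref{T1} applies.\hfill$\square$

\subsection{Application to two-layer flows}\label{SL}

Now consider two homogeneous irrotational layers under a rigid lid. Thus ${\cal T}=\{0\}$, the functions $E$ and $\rho$ are constant for $t>0$ and for $t<0$, and $\psi$ equals $M_1>0$ on the bottom and $-M_2<0$ on the lid. The function $\psi$ is harmonic off $I$, and the continuity of the pressure reads
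\begin{equation}\label{jump}
\tfrac12|\nabla\psi|_+^2-\tfrac12|\nabla\psi|_-^2=R-\gamma y\qquad\mbox{on}\quad I .
\end{equation}
Here $R$ and $\gamma$ are the jumps of $E$ and $g\rho$ at $t=0$, and the subscripts refer to the sign of $\psi$. The interface need not be a graph.

Denote by $\Psi_h$ the piecewise linear function taking the values $M_1$, $0$, $-M_2$ at $y=0$, $h$, $H$. The laminar flows are the functions $\Psi_h$ with $\Theta(h)=0$, where
$$
\Theta(h)=\frac d{dh}{\cal A}(\Psi_h)=R-\gamma h-\frac{M_1^2}{2h^2}+\frac{M_2^2}{2(H-h)^2}.
$$
Such a flow is critical or supercritical if $\Theta'(h)\ge0$.

\begin{theorem}\label{T4}
Every solitary wave with a critical or supercritical limit lies on one side of this limit, is symmetric, and is monotone on both sides of its axis. Every bore is monotone in $x$. For given $M_1$, $M_2$, $R$ and $\gamma$ there is at most one bore, up to translation and reflection.
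\end{theorem}

{\bf Proof.} The function $\Theta$ goes from $-\infty$ to $+\infty$ on $(0,H)$, and $\Theta'$ is strictly convex. So $\Theta$ has at most three zeros. Let $h_-$ and $h_+$ be the smallest and the largest of them. We claim that every solitary wave or bore satisfies
\begin{equation}\label{between}
\Psi_{h_-}\le\psi\le\Psi_{h_+}.
\end{equation}
This is the classical comparison with a laminar flow at the lowest point, cf.\ \cite{CS}. Put $h=\inf_Iy$; it is positive since $\psi$ is Lipschitz. The maximum principle for bounded harmonic functions, applied in $\{0<y<h\}$ and in $\{\psi<0\}$, gives $\psi\ge\Psi_h$. Suppose that $h<h_-$. Then the infimum is attained, because the limiting heights of the interface are zeros of $\Theta$. At the corresponding point $|\nabla\psi|_+\ge M_1/h$ and $|\nabla\psi|_-\le M_2/(H-h)$. Now (\ref{jump}) gives $\Theta(h)\ge0$, while $\Theta<0$ on $(0,h_-)$. Thus $h\ge h_-$ and $\psi\ge\Psi_h\ge\Psi_{h_-}$. The upper bound is obtained in the same way at the highest point.

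A zero $h$ with $\Theta'(h)\ge0$ is either $h_-$ or $h_+$. Indeed, otherwise $\Theta'$ would vanish on both sides of $h$ and would be negative at $h$ by strict convexity. So the first assertion follows from (\ref{between}) and Theorem \ref{T1}.

The two limits of a bore have equal flow force by Lemma \ref{L1}. Hence $\Theta$ changes sign between their interface heights, and these heights are $h_-$ and $h_+$. After a reflection we may assume that the limit at $+\infty$ is $\Psi_{h_-}$. By (\ref{between}) and Theorem \ref{T1} the bore is decreasing in $x$, and Theorem \ref{T2} gives the uniqueness.\hfill$\square$

\end{document}
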